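\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Uniform regularity in the incompressible limit]
{Liouville type theorems and uniform regularity of free boundaries in the incompressible limit of the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the porous medium equation with a source,
\[
\partial_t\rho=\Delta\rho^m+g\rho ,
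\]
as $m\to\infty$. We prove that flat free boundaries are $C^{1,\alpha}$ in space when the source is bounded, and $C^\infty$ in space when it is smooth, with a flatness threshold and estimates that do not depend on $m$. Near regular points of the limiting Hele-Shaw flow, this upgrades Hausdorff convergence of the free boundaries to convergence of all their space derivatives. The underlying linear result is a Schauder estimate for a parabolic equation with weight $|s|^a$ which is stable as $a$ decreases to the critical exponent $-1$. The proofs use blow-up at two time scales, with one Liouville theorem for each.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $x=(x',x_n)\in\R^n$, $n\ge2$, and $m>1$. This paper deals with nonnegative solutions of $\partial_t\rho=\Delta\rho^m+g\rho$, where $g$ is a bounded function. In terms of
\[
p=\frac m{m-1}\rho^{m-1}\qquad\text{and}\qquad \sigma=\frac1{m-1},
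\]
the equation becomes
\begin{equation}\label{pme}
\sigma\,(\partial_tp-|\nabla p|^2)=p\,(\Delta p+g).
\end{equation}
It degenerates where the pressure $p$ vanishes, and the set $\{p>0\}$ has a free boundary. For a front that advances into empty space, the incompressible limit $m\to\infty$ is the Hele-Shaw problem
\begin{equation}\label{hs}
-\Delta p=g\quad\text{in }\{p>0\},\qquad \partial_tp=|\nabla p|^2\quad\text{on }\partial\{p>0\}.
\end{equation}

This limit has a long history \cite{CF,GQ}. Since the work of Perthame, Quir\'os and V\'azquez \cite{PQV} it has been the standard link between density models and geometric models of tumour growth. Convergence of the solutions is well understood; see \cite{KP} for uniform convergence and \cite{DDP} for rates. For the free boundaries, the strongest general result we know is their convergence in the Hausdorff distance, proved by Tong and Zhang \cite{TZ}.

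Each of the two problems has its own regularity theory. For fixed $m$ and $g=0$ it was built in \cite{CVW,CW,DH,Koch}, and Kienzler, Koch and V\'azquez \cite{KKV} proved that flat free boundaries are smooth. For \eqref{hs} we refer to \cite{CJK,CG}. The flatness threshold and the estimates in \cite{KKV} depend on $m$, so they give no information in the limit, even when the limit is smooth. To our knowledge, it has remained open whether the regularity of the free boundary is uniform in $m$, and even whether the normal vectors converge. The corresponding question for phase transitions was addressed by Caffarelli and C\'ordoba \cite{CC}. Our main result answers it for \eqref{pme}. We write $Q_r=B_r\times(-r,0]$.

\begin{Theorem}\label{main}
Let $\alpha\in(0,1)$. There exist $m_0,\delta_0,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $m\ge m_0$, $0<\delta\le\delta_0$, and let $p$ be a solution of \eqref{pme} such that
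\[
|g|\le\delta,\qquad (x_n+t-\delta)_+\le p\le(x_n+t+\delta)_+\qquad\text{in }Q_1.
\]
Then there is a function $h$ such that $\{p>0\}=\{x_n+t>h(x',t)\}$ in $Q_{1/4}$, and the following hold.
\begin{itemize}
\item[i)] We have $|\partial_th|\le C\delta$ in $Q'_{1/4}$ and, for every $t\in(-1/4,0]$,
\[
\|h(\cdot,t)\|_{C^{1,\alpha}(B'_{1/4})}+\|\nabla p(\cdot,t)-e_n\|_{C^{0,\alpha}(B_{1/4}\cap\{p(\cdot,t)>0\})}\le C\delta .
\]
\item[ii)] Suppose that $g=G(x,t,p)$, where $G$ is a Borel function, smooth in $x$, with $|G|\le\delta$ and $|D_x^jG|\le K_j\delta$ for $j\ge1$. Then, for every $k\ge1$,
\[
|D_{x'}^kh|+|\partial_tD_{x'}^kh|\le C_k\delta\qquad\text{in }Q'_{1/4},
\]
where $C_k$ depends only on $n,\alpha,k,K_1,\dots,K_k$.
\end{itemize}
\end{Theorem}

The statement is local and concerns weak solutions. It assumes no monotonicity and no Aronson--B\'enilan inequality. Since $g$ is merely bounded in i), that part also applies when the growth rate is coupled to a nutrient.

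The difficulty can be seen in the linearization of \eqref{pme} at the travelling wave $(x_n+t)_+$. With $y=x_n+t$ and $z=(x',y)$, it reads
\begin{equation}\label{lin}
\sigma\,\partial_tw=y\Delta w+\sigma\,\partial_yw,\qquad\text{that is,}\qquad \sigma y^{\sigma-1}\partial_tw=\dv(y^\sigma\nabla w).
\end{equation}
If $y=s^2/4$, then $w$ is even in $s$ and
\[
y\,\partial_y^2w+\sigma\,\partial_yw=|s|^{-a}\partial_s(|s|^a\partial_sw),\qquad a=2\sigma-1.
\]
Sire, Terracini and Vita \cite{STV1} developed the Schauder theory of even solutions of elliptic equations with the weight $|s|^a$, for each $a>-1$; see \cite{AFV} for a parabolic version. Their key idea is to estimate a whole degenerating family of operators at once. One blows up along the family and rules out every possible limit by a Liouville theorem. We apply this idea with the exponent as the parameter, because $m\to\infty$ means $a\to-1$.

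At this endpoint a new feature appears: \eqref{lin} has two limits. In the \emph{slow time} $t$ it tends to the Laplace equation with a dynamic boundary condition. In the \emph{fast time} $\tau=t/\sigma$ it tends to $\partial_\tau W=y\Delta W$ with frozen boundary values. Taking both limits along the same sequence, we obtain the next estimate. The H\"older norms $\|\cdot\|_\alpha$ and seminorms $[\,\cdot\,]_\alpha$ are taken in space, uniformly in time, and the coefficients are only measurable in time.

\begin{Theorem}\label{schauder}
Let $\alpha\in(0,1)$. There exist $\sigma_0,\eta_0>0$, depending only on $n$ and $\alpha$, with the following property. Let $0<\sigma\le\sigma_0$, and let $w\in C(\overline{Q_1^+})$, with $\|\nabla w\|_{\alpha,Q_1^+}<\infty$, be a distributional solution of
\begin{equation}\label{lingen}
\sigma y^{\sigma-1}\partial_tw=\dv\big(y^\sigma(A\nabla w+F)\big)+y^\sigma(\mathbf b\cdot\nabla w+f)\qquad\text{in }Q_1^+,
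\end{equation}
where $\|A-\mathbb I\|_{\alpha,Q_1^+}\le\eta_0$, $|\mathbf b|\le1$, and $F,f$ are bounded. Then, for $r\in(0,1)$,
\[
\|\nabla w\|_{\alpha,Q_r^+}\le C(n,\alpha,r)\big(\|w\|_{L^\infty(Q_1^+)}+[F]_{\alpha,Q_1^+}+\|f\|_{L^\infty(Q_1^+)}\big).
\]
\end{Theorem}

The proof of Theorem \ref{main} has four steps:
\begin{enumerate}
\item we prove estimates and Liouville theorems for the two limit problems;
\item we prove a Harnack inequality at flat fronts which is uniform in $m$;
\item we improve the flatness by compactness, reading the new direction of the front from the slow limit and its new speed from the fast limit;
\item we prove Theorem \ref{schauder} by blow-up and apply it to the level sets of $p$.
\end{enumerate}

Steps (2) and (3) follow the scheme of De Silva \cite{DS}. The use of planar profiles with time dependent slope, and of two time scales, comes from the work of De Silva, Forcillo and Savin \cite{DFS} on the Stefan problem, where the equation in the positivity set does not degenerate. The slow limit is the linearization of \eqref{hs} used in \cite{CG}. Proofs of Schauder estimates by blow-up go back to Simon \cite{Sim}, and the divergence form of the equation for the level sets is taken from Koch \cite{Koch}.

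For fixed $m$ and $g=0$, flat free boundaries are smooth in time as well. Under the assumptions of Theorem \ref{main}, the Lipschitz bound in time is the best uniform one.

\begin{Example}
Let $c(t)=1+\frac\delta4\sin(t/\sqrt\sigma)$ and $b(t)=\int_0^tc$. Then $p=c(t)(x_n+b(t))_+$ solves \eqref{pme} with $g=\sigma c'/c$, which tends to $0$ uniformly as $\sigma\to0$. For large $m$ all the assumptions of Theorem \ref{main} hold. The functions $\partial_th=-\frac\delta4\sin(t/\sqrt\sigma)$ have no common modulus of continuity.
\end{Example}

Our last result concerns the incompressible limit itself.

\begin{Theorem}\label{limit}
Let $p_m$ be solutions of \eqref{pme} with $g=G(x,t,p_m)$, where $G$ and all its derivatives in $x$ are locally bounded.
\begin{itemize}
\item[i)] Suppose that, near a point $(x_0,t_0)$, we have $p_m\to\varphi_+$ uniformly for some $\varphi\in C^1$, and that $p_m$ vanishes on each compact subset of $\{\varphi<0\}$ for large $m$. Suppose also that $\varphi=0$ and $\partial_t\varphi=|\nabla\varphi|^2>0$ at $(x_0,t_0)$. Then, in a fixed neighbourhood of this point and for large $m$, the free boundaries of $p_m$ and $\varphi_+$ are graphs of functions $h_m$ and $h_\infty$ in the direction $\nabla\varphi(x_0,t_0)$, and
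\[
\sup_t\|h_m(\cdot,t)-h_\infty(\cdot,t)\|_{C^k}\to0\qquad\text{for every }k.
\]
\item[ii)] Let $G=G(p)$ be smooth and nonincreasing on $\R$. Let $\varphi\in C^\infty(\R^n\times[0,T])$ satisfy $\varphi\le-1$ outside a ball and $\nabla\varphi\ne0$ on $\{\varphi=0\}$, and suppose that $\varphi_+$ solves \eqref{hs} with $g=G(\varphi)$. Let $p_m$ solve the Cauchy problem with datum $\varphi_+(\cdot,0)$. Then {\rm i)} applies at every point of $\{\varphi=0\}$ with $0<t_0<T$, and for all $k\in\mathbb N$ and $\gamma\in(0,1)$,
\[
\sup_t\|h_m(\cdot,t)-h_\infty(\cdot,t)\|_{C^k}\le C_{k,\gamma}\,m^{-\gamma}.
\]
\end{itemize}
\end{Theorem}

The two modes of convergence assumed in i) are of the kind studied in \cite{KP,TZ}. In ii) we verify them directly. We make no claim at singular points of the limit, and we do not consider drifts.

\medskip
\noindent{\bf Notations.}

\smallskip
\begin{tabular}{ll}
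$z=(x',y)$, $\Sigma=\{y=0\}$ & variables attached to the front, flat boundary\\
$B_r^+=B_r\cap\{y>0\}$, $B_r'\subset\R^{n-1}$ & half ball, tangential ball\\
$Q_r^+$, $Q_r'$ & $B_r^+\times(-r,0]$, $B_r'\times(-r,0]$\\
$\nabla'$, $\Delta'$ & gradient and Laplacian in $x'$\\
$\one_+$, $\delta_\Sigma$ & indicator of $\{y>0\}$, surface measure on $\Sigma$\\
$[F]_{\alpha,Q_r^+}$ & $\sup_{-r<t\le0}\,[F(\cdot,t)]_{C^{0,\alpha}(B_r^+)}$\\
$\|F\|_{\alpha,Q_r^+}$ & $\|F\|_{L^\infty(Q_r^+)}+[F]_{\alpha,Q_r^+}$
\end{tabular}

\tableofcontents

\section{Setting and preliminary results}

\subsection{Solutions and changes of variables}
Throughout, $0<\sigma\le1$. A \emph{solution} of \eqref{pme} is a continuous function $p\ge0$, with $\nabla p^{1+\sigma}\in L^2_{\rm loc}$, such that
\begin{equation}\label{weak}
\partial_tp^\sigma=\frac1{1+\sigma}\Delta p^{1+\sigma}+gp^\sigma
\end{equation}
in the sense of distributions. Up to a constant factor this is the equation for $\rho$. Allowing a source makes the class of solutions invariant under changes of speed, as the chain rule in \eqref{weak} shows.

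\begin{Lemma}\label{speed}
Let $p$ be a solution, $r>0$, $O$ a rotation, $c=c(t)$ a positive $C^1$ function, and $b(t)=\int_0^tc$. Define a new time $\tilde t$ by $r\tilde t=b(t)$. Then
\[
\tilde p(x,\tilde t)=\frac{p(rOx,t)}{r\,c(t)}
\quad\text{is a solution with source}\quad
\tilde g(x,\tilde t)=\frac r{c(t)}\Big(g(rOx,t)-\sigma\frac{c'(t)}{c(t)}\Big).
\]
\end{Lemma}

We often use the \emph{moving frame} $(z,t)$, where $z=(x',y)$ and $y=x_n+t$, without renaming functions. In it, $\partial_t$ becomes $\partial_t+\partial_y$. We put $\cQ_r=\{|z|<r,\ -r<t\le0\}$, so that $\cQ_{1/2}\subset Q_1$. Equation \eqref{pme} takes the form $\cP p=gp$, where
\[
\cP\varphi=\sigma(\partial_t\varphi+\partial_y\varphi-|\nabla\varphi|^2)-\varphi\Delta\varphi .
\]

\subsection{Comparison with barriers}
We use the classical comparison principle for $\partial_t\rho=\Delta\rho^m$: a bounded weak subsolution and a bounded weak supersolution in a smooth straight cylinder are ordered if they are ordered on its parabolic boundary \cite[Chapter 6]{Vaz}.

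\begin{Lemma}\label{comp}
In the moving frame, let $D$ be a bounded domain and $p$ a solution on $\overline D\times[t_1,t_2]$ with $|g|\le\gamma$. Let $\varphi$ be smooth there, with $\nabla\varphi\ne0$ on $\{\varphi=0\}$. Suppose that $\cP\varphi\le-\gamma\varphi$ in $\{\varphi>0\}$, and that $\varphi_+\le p$ at time $t_1$ and near $\partial D\times[t_1,t_2]$. Then $\varphi_+\le p$ everywhere. The same holds for the inequality $\varphi_+\ge p$ if $\cP\varphi\ge\gamma\varphi$ in $\{\varphi>0\}$.
\end{Lemma}

\begin{proof}
The function $\varphi^{\sigma-1}$ is integrable on $\{\varphi>0\}$. In the original frame we therefore have, in distributions,
\begin{equation}\label{barweak}
\partial_t\varphi_+^\sigma-\frac1{1+\sigma}\Delta\varphi_+^{1+\sigma}=\varphi^{\sigma-1}\,\cP\varphi\;\one_{\{\varphi>0\}} .
\end{equation}
In the first case, $\varphi_+$ is thus a subsolution and $p$ a supersolution of \eqref{weak} with the constant source $-\gamma$. The transformation of Lemma \ref{speed} with $c=e^{-\gamma t/\sigma}$ removes this source. Since the ordering holds near the lateral boundary, on short time intervals we may replace the moving domain by a fixed smooth one. Finitely many applications of the classical principle give the claim. The second case is symmetric.
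\end{proof}

\subsection{Estimates away from the free boundary}\label{interior}
Consider a region of the moving frame where $K^{-1}\le p\le K$ and $|g|\le1$, and use the fast time $\tau=(t-t_0)/\sigma$. The function $q=(p^\sigma-1)/\sigma$ is a smooth function of $p$ with smooth inverse, uniformly in $\sigma$, and
\[
\partial_\tau q+\sigma\partial_yq=\dv(p\nabla q)+gp^\sigma .
\]
We apply in turn the De Giorgi--Nash theorem, the gradient H\"older estimate for equations in divergence form, and the $L^l$ estimates \cite{Lie}. They give interior bounds for $p$ in $W^{2,1}_l$, for every $l<\infty$, independent of $\sigma$. In particular $p$ and $\nabla p$ are bounded and H\"older continuous in $(z,\tau)$.

For constants $s$ and $\eps>0$, the function $u=(p-y-s)/\eps$ solves
\begin{equation}\label{fastlin}
\partial_\tau u=p\Delta u+\sigma\nabla p\cdot\nabla u+p\,g/\eps .
\end{equation}
The interior $W^{2,1}_l$ estimates and the parabolic Harnack inequality hold for \eqref{fastlin}, with constants independent of $\sigma$ and $\eps$.

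\section{Liouville theorems}

Both limit problems are invariant under dilation of space and time by the same factor. We prove local estimates first and deduce the Liouville theorems by scaling. In this section constants depend only on $n$, on the order of differentiation and on the radii involved.

\subsection{The slow limit}
The problem $\Delta u=0$ in $\{y>0\}$, $\partial_tu=\partial_yu$ on $\Sigma$, will arise in the distributional form
\begin{equation}\label{slow}
(\partial_t+\partial_y)(u^0\delta_\Sigma)=\Delta(u\one_+),
\end{equation}
where $u=u(z,t)$ is bounded and $u^0=u^0(x',t)$ is bounded and continuous.

\begin{Lemma}\label{slowreg}
Let $(u,u^0)$ solve \eqref{slow} in $Q_1$, with $|u|,|u^0|\le1$. Then, for almost every $t\in(-1/2,0]$,
\[
\|u(\cdot,t)\|_{C^3(B_{1/2}^+)}\le C,\qquad u=u^0\quad\text{and}\quad\partial_yu=\partial_tu^0\quad\text{on }B'_{1/2}.
\]
In particular $\nabla'u^0$, $D^2_{x'}u^0$ and $\partial_t\nabla'u^0$ are bounded by $C$ in $Q'_{1/2}$. Moreover, for every $t\in(-1/2,0]$ the function $u^0(\cdot,t)$ has a harmonic extension to $B_{1/2}^+$ with $C^2$ norm at most $C$.
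\end{Lemma}

\begin{proof}
Mollify in $(x',t)$. Since $\partial_y^2u=-\Delta'u$ for $y>0$, the mollified function is smooth up to $\Sigma$. Comparing the coefficients of $\partial_y\delta_\Sigma$ and $\delta_\Sigma$ in \eqref{slow} gives $u=u^0$ and $\partial_tu=\partial_yu$ on $\Sigma$.

Let $\zeta\ge0$ be a cut-off function which vanishes near $|z|=1$ and near $t=-1$. Multiplying $\Delta u=0$ by $\zeta^2u$, we find
\[
\frac12\frac d{dt}\int_\Sigma\zeta^2u^2+\int_{y>0}\nabla u\cdot\nabla(\zeta^2u)
=\int_\Sigma\zeta\,\partial_t\zeta\,u^2\le C\int_{y>0}|\partial_y(\zeta u^2)| .
\]
By Young's inequality,
\[
\sup_t\int_\Sigma\zeta^2u^2+\iint_{y>0}\zeta^2|\nabla u|^2\le C\iint_{\{y>0\}\cap\operatorname{supp}\zeta}u^2 .
\]
Derivatives in $x'$ solve the same problem. By induction and the Sobolev embedding, all the derivatives of $u^0$ in $x'$ are bounded in $Q'_{3/4}$. Boundary estimates for harmonic functions then bound all the space derivatives of $u$ in $Q_{1/2}^+$. These bounds and the boundary conditions persist when the mollification is removed. The last assertion follows from the continuity of $u^0$, by taking limits of $u(\cdot,t)$ along admissible times.
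\end{proof}

\subsection{The fast limit}
In the variable $s=2\sqrt y$, the next equation has the weight $|s|^{-1}$. Dividing by $y$ turns the exponent $a=-1$ into $2-a=3$, as in \cite{STV2}.

\begin{Lemma}\label{fastreg}
Let $W\in C(\overline{Q_1^+})$ satisfy $|W|\le1$ and
\begin{equation}\label{fast}
\partial_\tau W=y\Delta W\quad\text{for }y>0,\qquad W=0\quad\text{on }\Sigma .
\end{equation}
Then $Z=W/y$ satisfies $|Z|+|\nabla Z|+|\partial_\tau Z|\le C$ in $Q_{1/2}^+$.
\end{Lemma}

\begin{proof}
Let $|x_0'|\le r<1$. The function
\[
\Psi=\frac{|x'-x_0'|^2+ny-(n-1)y^2}{(1-r)^2}+1-e^{-y/(\tau+1)}
\]
solves $\partial_\tau\Psi=y\Delta\Psi$. The first term is at least $|z-(x_0',0)|^2/(1-r)^2$. The remaining part is nonnegative, and tends to $1$ as $\tau\to-1$ when $y>0$. The maximum principle gives $|W|\le\Psi$. Taking $x'=x_0'$, we obtain $|W|\le Cy$ in $Q_r^+$.

In a cylinder of size comparable to its distance from $\Sigma$, the equation is uniformly parabolic after scaling. Hence $|\nabla W|+|\partial_\tau W|\le C$ in every smaller half cylinder. We apply these two bounds repeatedly to tangential difference quotients. It follows that in $Q^+_{9/10}$ each $D^k_{x'}W$ is Lipschitz and satisfies $|D^k_{x'}W|\le Cy$. In particular $Z$ and $\nabla'Z$ are bounded.

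Now fix $x'$ and put $y=|s|^2/4$ with $s\in\R^4$. For $s\ne0$,
\[
\partial_\tau Z=y\,\partial_y^2Z+2\partial_yZ+\Delta'W=\Delta_sZ+\Delta'W .
\]
Since $Z$ is bounded, the equation holds across $s=0$: a cut-off at $|s|\sim\varrho$ produces errors of order $\varrho^2$. The term $\Delta'W$ is Lipschitz, so the Schauder estimates for the heat equation bound $\partial_\tau Z$ and $D_s^2Z$. As $Z$ is radial in $s$, they also bound $\partial_yZ=2|s|^{-1}\partial_{|s|}Z$.
\end{proof}

\begin{Theorem}\label{liouville}
The following hold.
\begin{itemize}
\item[i)] If $(u,u^0)$ is a bounded solution of \eqref{slow} in $\R^n\times(-\infty,0]$, then $u^0$ does not depend on $x'$.
\item[ii)] If $W$ is a continuous solution of \eqref{fast} in $\{y\ge0,\ \tau\le0\}$ and $\sup_{Q_R^+}|W|=o(R^2)$ as $R\to\infty$, then $W$ is a constant multiple of $y$.
\end{itemize}
\end{Theorem}

\begin{proof}
Rescale Lemmas \ref{slowreg} and \ref{fastreg}. In the cylinders of radius $R/2$ they give $|\nabla'u^0|\le C/R$, and a Lipschitz constant for $W/y$ at most $CR^{-2}\sup_{Q_R^+}|W|$. Let $R\to\infty$.
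\end{proof}

\section{Uniform H\"older bounds at flat fronts}

In this section we work in the moving frame. A gain of pressure at one interior point persists only for a time of order $\sigma$, too short to move the front. We therefore collect the gains from a number of time intervals of order $1/\sigma$.

\begin{Lemma}\label{harnack}
There exist $\eta_1,r_1,\theta_1\in(0,1/2)$, depending only on $n$, with the following property. Let $\sigma\le\eta_1$, let $-\eta_1\le s_1<s_2\le\eta_1$, and put $\eps=s_2-s_1$. Let $p$ be a solution with $|g|\le\eta_1\eps$ and
\begin{equation}\label{trap}
(y+s_1)_+\le p\le(y+s_2)_+
\end{equation}
in $\cQ_1$. Then \eqref{trap} holds in $\cQ_{r_1}$ either with $s_1+\theta_1\eps$ in place of $s_1$, or with $s_2-\theta_1\eps$ in place of $s_2$.
\end{Lemma}

\begin{proof}
The constants $\nu$, $L\ge2$, $\kappa$ and $\eta_1$ will be fixed in this order. The constants $C$ depend only on $n$.

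\smallskip
\noindent{\bf Step 1: the interior gain.}
For $y>1/4$ the function $u=(p-y-s_1)/\eps$ takes values in $[0,1]$. Let $t_j=-\frac12+jL\sigma$ for $0\le j<N=\lfloor1/(4L\sigma)\rfloor$. If $\eta_1$ is small, then $N\ge1/(8L\sigma)$. One of the functions $u$ and $1-u$, which we call $\hat u$, satisfies $\hat u(e_n/2,t_j)\ge1/2$ for all $j$ in a set $J$ of at least $N/2$ indices.

Let $\mathcal K=\{|x'|\le\frac12,\ |y-\frac12|\le\frac18\}$. By the Harnack inequality for \eqref{fastlin}, there is $\kappa=\kappa(n,L)\in(0,1)$ such that, for small $\eta_1$,
\[
\hat u\ge\kappa\quad\text{in }\mathcal K\times[t_j+\sigma,t_j+L\sigma],\qquad j\in J.
\]
Fix $\vartheta\in C_c^\infty((\frac12,1))$ with $0\le\vartheta\le1$ and $\int\vartheta\ge\frac14$, and set
\[
\beta(t)=\sum_{j\in J}\vartheta\Big(\frac{t-t_j}{L\sigma}\Big).
\]
Then $0\le\beta\le1$ and
\begin{equation}\label{gain}
\hat u\ge\kappa\beta(t)\ \text{ in }\mathcal K\times[-\tfrac12,0],\qquad
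\sigma|\beta'|\le\frac CL,\qquad\int_{-1/2}^{-1/4}\beta\ge\frac1{64}.
\end{equation}

\smallskip
\noindent{\bf Step 2: the barrier.}
Let $\chi(x')$ be the first Dirichlet eigenfunction of $B'_{1/2}$, with $\chi(0)=1$ and $-\Delta'\chi=\Lambda^2\chi$. Put
\[
S(y)=\frac{\sinh(\Lambda y)}{\sinh(\Lambda/2)},\qquad E(y)=S(\tfrac12-y).
\]
Let $b$ solve $b'=E'(0)b+S'(0)\beta$ with $b(-\frac12)=0$. Then $|b|+|b'|\le C$. By \eqref{gain}, there is $\nu=\nu(n)\in(0,1)$ such that $b\ge8\nu$ on $[-\frac14,0]$. On $D\times[-\frac12,0]$, where $D=B'_{1/2}\times(-\frac12,\frac12)$, define
\[
\psi_1=b(t)\chi E(y)-\nu(2+t-y^2),\qquad\psi=\psi_1+\beta(t)\chi S(y).
\]
These functions satisfy
\[
\Delta\psi=2\nu,\qquad \partial_t\psi_1-\partial_y\psi=-\nu\quad\text{on }\Sigma .
\]
For small $\mu\ne0$, of either sign, set
\[
d=y+\mu\psi_1,\qquad\varphi=d+\mu\beta(t)\chi S(d).
\]
We evaluate $S$ at $d$ so that the large term containing $\beta'$ vanishes on $\{\varphi=0\}$. We have $\frac12\le\varphi/d\le2$ and $\varphi=y+\mu\psi+O(\mu^2)$ in $C^2(D)$, and
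\[
\partial_t\varphi=\mu\,\partial_t\psi_1+\mu\beta'\chi S(d)+O(\mu^2),\qquad
\partial_y\varphi-|\nabla\varphi|^2=-\mu\,\partial_y\psi+O(\mu^2).
\]
In $\{\varphi>0\}$ we also have $|y|\le C(\varphi+|\mu|)$ and $|S(d)|\le C\varphi$. Therefore, in this set,
\begin{equation}\label{barineq}
\frac{\cP\varphi}\mu\le\sigma\big(-\nu+C|\mu|+C\varphi\big)+\varphi\Big(\frac CL+C|\mu|-2\nu\Big)\le-\nu\varphi ,
\end{equation}
once $L$ is large and $\sigma,|\mu|$ are small.

\smallskip
\noindent{\bf Step 3: comparison.}
Note that $2+t-y^2\ge5/4$. For small $|\mu|$ it follows that $(\varphi-y)/\mu\le0$ at $t=-\frac12$ and near $|x'|=\frac12$, and that $(\varphi-y)/\mu\le\beta(t)$ near $y=\frac12$. Near $y=-\frac12$, both $\varphi_+$ and $p$ vanish.

If $\hat u=u$, take $\mu=\kappa\eps$. By \eqref{trap}--\eqref{barineq}, Lemma \ref{comp} applies when $\eta_1\le\nu\kappa$, and gives $p\ge\varphi_+(x',y+s_1,t)$. If $\hat u=1-u$, take $\mu=-\kappa\eps$ and obtain in the same way $p\le\varphi_+(x',y+s_2,t)$.

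Finally, $\psi(0,t)\ge6\nu$ for $t\ge-\frac14$, and $|\nabla\psi|\le C$. Thus $(\varphi-y)/\mu\ge\nu$ in $\cQ_{2r_1}$ for some $r_1=r_1(n)$. Taking $\eta_1\le r_1$, we conclude with $\theta_1=\nu\kappa/2$.
\end{proof}

\begin{Proposition}\label{compact}
Let $\sigma_k,\eps_k\to0$, and let $p_k$ be solutions in $\cQ_{1/2}$ with $|g_k|\le\eps_k$ and $(y-\eps_k)_+\le p_k\le(y+\eps_k)_+$. Along a subsequence, there is a continuous function $\omega^0$ on $Q'_{1/4}$, with $|\omega^0|\le1$, such that for every $r\in(0,\frac14)$ and all large $k$
\begin{equation}\label{layer}
\big(y+\eps_k(\omega^0-Cr^\theta)\big)_+\le p_k\le\big(y+\eps_k(\omega^0+Cr^\theta)\big)_+
\end{equation}
whenever $|y|<r$ and $(x',t)\in Q'_{1/4}$. Here $C,\theta>0$ depend only on $n$.
\end{Proposition}

\begin{proof}
Fix $(x_0',t_0)\in Q'_{1/4}$ and consider cylinders with vertex $(x_0',0,t_0)$. Let $\varrho_j=\varrho_0r_1^j$, where $\varrho_0=\min\{\frac14,\sqrt{\eta_1}\}$. We claim that, as long as $\varrho_j\ge\eps_k/\eta_1$, \eqref{trap} holds in the cylinder of radius $\varrho_j$ with $s_1,s_2\in[-\eps_k,\eps_k]$ and $s_2-s_1=2\eps_k(1-\theta_1)^j$. This follows by induction from Lemma \ref{harnack}, rescaled by $\varrho_j$, because the rescaled source is bounded by
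\[
\varrho_j\eps_k\le\eta_1\,\frac{2\eps_k(1-\theta_1)^j}{\varrho_j}.
\]
Hence, for $C\eps_k\le r\le\frac14$, \eqref{trap} holds in the cylinder of radius $r$ with $s_2-s_1\le C\eps_kr^\theta$.

Set $\omega_k^0(x',t)=(p_k(x',2\eps_k,t)-2\eps_k)/\eps_k$. These functions are bounded by $1$, and their oscillation on sets of diameter $r$ is at most $C(r+\eps_k)^\theta$. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a continuous function $\omega^0$. Since $\eps_k\omega_k^0(x_0',t_0)\in[s_1,s_2]$, we obtain \eqref{layer}.
\end{proof}

\section{Uniform bounds in $C^{1,\alpha}$ spaces}

\begin{Proposition}\label{improve}
Let $\alpha\in(0,1)$. There exist $C_0=C_0(n)$ and $\lambda,\eta\in(0,1)$, depending only on $n$ and $\alpha$, with the following property. Let $\sigma,\eps\in(0,\eta]$, and let $p$ be a solution in $Q_1$ such that
\begin{equation}\label{flat}
\begin{gathered}
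0\in\partial\{p(\cdot,0)>0\},\qquad(x_n+t-\eps)_+\le p\le(x_n+t+\eps)_+,\\
|g|\le\eps,\qquad\osc_{B_1}g(\cdot,t)\le\eta\eps\quad\text{for a.e. }t.
\end{gathered}
\end{equation}
Then there are a rotation $O$ and a function $c\in C^1([-2\lambda,0])$, with
\begin{equation}\label{param}
|Oe_n-e_n|+|c-1|+\sigma|c'|\le C_0\eps,
\end{equation}
such that the function $\tilde p$ of Lemma \ref{speed}, with $r=\lambda$, satisfies \eqref{flat} in $Q_1$ with $\lambda^\alpha\eps$ in place of $\eps$.
\end{Proposition}

\begin{proof}
Let $\lambda\le1/100$. The constants $C$ below depend only on $n$. Put
\[
\mathcal R=\{|x'|\le\lambda,\ |y|\le3\lambda,\ -2\lambda\le t\le0\},
\]
a set which contains $\{|x|<\lambda,\ -2\lambda\le t\le0\}$. It suffices to show that for each such $\lambda$, if $\eta$ is small, there are $e=Oe_n$ and $c$ satisfying \eqref{param} and
\begin{equation}\label{goal}
\big|p-c(t)\big(x\cdot e+b(t)\big)\big|\le C\lambda^2\eps\quad\text{in }\mathcal R\cap\{p>0\},\qquad b(t)=\int_0^tc .
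\end{equation}
Indeed, we may assume $c\ge\frac12$. From a point of $\mathcal R$ where $p=0$, move upwards until the closure of $\{p(\cdot,t)>0\}$ is reached; this happens at some $y\le\eps$. There $x\cdot e+b\le2C\lambda^2\eps$, so the same holds at the starting point. Hence $p$ lies between the functions $c\,(x\cdot e+b\pm2C\lambda^2\eps)_+$ in all of $\mathcal R$. The new source satisfies $|\tilde g|\le(2+4C_0)\lambda\eps$ and $\osc\tilde g\le2\lambda\eta\eps$. The proposition follows by fixing $\lambda$ small.

To prove \eqref{goal} by contradiction, take solutions $p_k$ satisfying the assumptions with $\eta=\eta_k\to0$. We show that \eqref{param} and \eqref{goal} can be achieved along a subsequence. No relation between $\sigma_k$ and $\eps_k$ is assumed. We work in the moving frame, put $\omega_k=(p_k-y)/\eps_k$, and take $\omega^0$ from Proposition \ref{compact}. Note that $|\omega_k|\le1$ in $\{p_k>0\}$. Since the origin is a free boundary point, \eqref{layer} gives $\omega^0(0,0)=0$.

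\smallskip
\noindent{\bf Step 1: the slow limit.}
Along a subsequence, $\omega_k\one_{\{y>\eps_k\}}\rightharpoonup\bar\omega\one_+$ and $g_k/\eps_k\rightharpoonup\bar f$ weakly-$*$ in $L^\infty$. The function $\bar f$ depends only on $t$, by \eqref{flat}. Subtract from \eqref{weak} the equation for the travelling wave $y_+$. This gives
\begin{equation}\label{diff}
(\partial_t+\partial_y)R_k=\Delta U_k+\frac{g_k}{\eps_k}p_k^{\sigma_k},
\end{equation}
where
\[
R_k=\frac{p_k^{\sigma_k}-y_+^{\sigma_k}}{\eps_k},\qquad
U_k=\frac{p_k^{1+\sigma_k}-y_+^{1+\sigma_k}}{(1+\sigma_k)\eps_k}.
\]
The functions $U_k$ are uniformly bounded and vanish for $y<-\eps_k$, and $U_k-\omega_k\to0$ locally uniformly in $\{y>0\}$. Thus $U_k\rightharpoonup\bar\omega\one_+$. Also $p_k^{\sigma_k}\to\one_+$ boundedly and almost everywhere.

For bounded $s$, the function $((y+\eps_ks)_+^{\sigma_k}-y_+^{\sigma_k})/\eps_k$ has one sign. It tends to $0$ uniformly for $|y|\ge r$, and its integral over $(-r,r)$ equals
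\[
\frac1{\eps_k}\int_r^{r+\eps_ks}y^{\sigma_k}\,dy=s+o(1).
\]
By the flatness and \eqref{layer}, the integrals $\int|R_k|\,dy$ are bounded, $R_k\to0$ away from $\Sigma$, and $\int_{-r}^rR_k\,dy=\omega^0+O(r^\theta)+o(1)$. Hence $R_k\to\omega^0\delta_\Sigma$ in distributions.

Passing to the limit in \eqref{diff}, we see that $u=\bar\omega+\bar f(t)y^2/2$ and $u^0=\omega^0$ solve \eqref{slow} in $\cQ_{1/4}$. Let $\xi=\nabla'\omega^0(0,0)$. Lemma \ref{slowreg} gives $|\xi|\le C$ and, for $|x'|\le\lambda$ and $-2\lambda\le t\le0$,
\begin{gather}
|\omega^0(x',t)-\omega^0(0,t)-\xi\cdot x'|\le C\lambda^2,\label{tang}\\
\Big|\frac{\bar\omega(\lambda e_n,t)-\omega^0(0,t)}\lambda-\partial_t\omega^0(0,t)\Big|\le C\lambda\quad\text{for a.e. }t.\label{norm}
\end{gather}

\smallskip
\noindent{\bf Step 2: the fast limits.}
Let $t_k\in[-2\lambda,0]$ be any sequence, with $t_k\to t_*$, and put $W_k(z,\tau)=\omega_k(z,t_k+\sigma_k\tau)$ for $\tau\le0$. By Section \ref{interior}, a subsequence converges locally uniformly in $\{y>0\}$ to a solution of
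\[
\partial_\tau W=y\,(\Delta W+f(\tau)),\qquad|W|\le1,\quad|f|\le1 .
\]
By \eqref{layer}, $|W-\omega^0(x',t_*)|\le Cy^\theta$. Let $H$ be the harmonic extension of $\omega^0(\cdot,t_*)$ to $B_{1/8}^+$ given by Lemma \ref{slowreg}. Then $W-H-y\int_0^\tau f$ solves \eqref{fast}. By Lemma \ref{fastreg} and the $C^2$ bound on $H$,
\begin{equation}\label{expansion}
W=\omega^0(x',t_*)+yZ(z,\tau),\qquad |Z|+|\nabla Z|+|\partial_\tau Z|\le C\quad\text{in }Q_{1/16}^+ .
\end{equation}

Define
\[
\ell_k(t)=\frac{\omega_k(\lambda e_n,t)-\omega^0(0,t)}\lambda .
\]
We claim that, for large $k$ and all $t\in[-2\lambda,0]$,
\begin{gather}
|\ell_k(t)|\le C,\qquad\sup_{-\lambda\le\tau\le0}|\ell_k(t+\sigma_k\tau)-\ell_k(t)|\le C\lambda,\label{slope}\\
|\omega_k(z,t)-\omega^0(x',t)-y\,\ell_k(t)|\le C\lambda^2\quad\text{in }\mathcal R\cap\{p_k>0\}.\label{bulk}
\end{gather}
It is enough to check these bounds along subsequences of arbitrary sequences of points $(z_k,t_k)\to(z_*,t_*)$. We have $\ell_k(t_k+\sigma_k\tau)\to Z(\lambda e_n,\tau)$ uniformly in $\tau\in[-\lambda,0]$, so \eqref{slope} follows from \eqref{expansion}. If $y_*=0$, the left-hand side of \eqref{bulk} tends to $0$ by \eqref{layer}. If $y_*>0$, it tends to $y_*|Z(z_*,0)-Z(\lambda e_n,0)|\le C\lambda^2$. This proves the claim.

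\smallskip
\noindent{\bf Step 3: the new profile.}
Let $\bar\ell_k(t)$ be the average of $\ell_k$ over $[t-\sigma_k\lambda,t]$. By \eqref{slope},
\[
|\bar\ell_k|+\sigma_k|\bar\ell_k'|\le C,\qquad|\bar\ell_k-\ell_k|\le C\lambda .
\]
The functions $\omega_k$ are equi-Lipschitz in $z$ near $\lambda e_n$, so $\omega_k(\lambda e_n,\cdot)\rightharpoonup\bar\omega(\lambda e_n,\cdot)$ weakly-$*$. The primitives of $\ell_k$ therefore converge uniformly. From \eqref{norm} and $\omega^0(0,0)=0$ we get, for large $k$,
\[
\Big|\int_0^t\bar\ell_k-\omega^0(0,t)\Big|\le C\lambda^2,\qquad-2\lambda\le t\le0 .
\]
Together with \eqref{tang} and \eqref{bulk}, this shows that in $\mathcal R\cap\{p_k>0\}$
\[
\Big|p_k-y-\eps_k\Big(\xi\cdot x'+\int_0^t\bar\ell_k+y\,\bar\ell_k(t)\Big)\Big|\le C\lambda^2\eps_k .
\]
Choose $c=1+\eps_k\bar\ell_k$ and $e=(\eps_k\xi,1)/|(\eps_k\xi,1)|$. Then \eqref{param} holds. The expression subtracted from $p_k$ equals $c\,(x\cdot e+b)+O(\eps_k^2)$, and \eqref{goal} follows for large $k$.
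\end{proof}

\begin{proof}[Proof of the space estimates in Theorem \ref{main} i)]
Fix $t_0\in(-\frac12,0]$ and a point $x_0\in B_{7/8}\cap\partial\{p(\cdot,t_0)>0\}$. The function $p_0=8p(x_0+x/8,t_0+t/8)$ satisfies \eqref{flat} with $\eps_0=16\delta/\eta$, which is at most $\eta$ if $\delta_0$ is small. Iterating Proposition \ref{improve}, we obtain solutions $p_j$ that satisfy \eqref{flat} with $\eps_j=\lambda^{j\alpha}\eps_0$, and
\[
p_j(x,0)=\frac{p(x_0+r_jO_jx,t_0)}{r_jc_j},\qquad r_j=\lambda^j/8,
\]
for some rotations $O_j$ and numbers $c_j>0$. By \eqref{param}, the vectors $V_j=c_jO_je_n$ converge to a vector $V(x_0)$, with $|V_j-V(x_0)|\le C\delta r_j^\alpha$ and $V_0=e_n$.

For $|x-x_0|<\frac18$, the flatness of the $p_j$ shows that $p(x,t_0)>0$ if $(x-x_0)_n>C\delta|x-x_0|$, and $p(x,t_0)=0$ if $(x-x_0)_n<-C\delta|x-x_0|$. All free boundary points lie in the strip $|x_n+t_0|\le\delta$. Hence, in $B_{3/4}$, the positivity set is the region above a graph with Lipschitz constant at most $C\delta$.

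Let $0<d\le\frac1{16}$, and choose $j$ with $\lambda r_j<2d\le r_j$. In the variables of $p_j$, the ball $B=B_{d/2}(x_0+de_n)$ lies in $\{|x|\le\frac34,\ x_n\ge\lambda/8\}$. The interior estimates for \eqref{fastlin}, applied to $(p_j-y)/\eps_j$, give
\begin{equation}\label{whitney}
|\nabla p(\cdot,t_0)-V(x_0)|\le C\delta d^\alpha\ \text{ in }B,\qquad[\nabla p(\cdot,t_0)]_{C^{0,\alpha}(B)}\le C\delta .
\end{equation}
For two nearby free boundary points $x_0,x_1$, the corresponding balls with $d=4|x_0-x_1|$ intersect. Thus $|V(x_0)-V(x_1)|\le C\delta|x_0-x_1|^\alpha$.

Now take two points of the positivity set. If their distance is less than half the height of one of them above the graph, use the second bound in \eqref{whitney}. Otherwise use the first bound at both points, and the H\"older continuity of $V$. At a fixed distance from the graph, Section \ref{interior} applies directly. We conclude that
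\[
\|\nabla p(\cdot,t_0)-e_n\|_{C^{0,\alpha}(B_{3/4}\cap\{p(\cdot,t_0)>0\})}\le C\delta .
\]

In particular $\partial_np\ge\frac12$ in this set, and we may take the pressure as an independent variable. From now on $y$ denotes this variable. Define $v$ in $Q_{1/3}^+$ by
\begin{equation}\label{hodo}
p\big(x',\,y-t+v(x',y,t),\,t\big)=y .
\end{equation}
Then $\nabla'v=-\nabla'p/\partial_np$ and $1+\partial_yv=1/\partial_np$, so that
\begin{equation}\label{vest}
|v|\le\delta,\qquad\|\nabla v\|_{\alpha,Q_{1/3}^+}\le C\delta .
\end{equation}
The function $v$ is continuous for $y>0$ and uniformly Lipschitz in $y$, hence continuous up to $\Sigma$. The free boundary is given by $h(x',t)=v(x',0,t)$. This proves i), except for the bound on $\partial_th$, which follows from \eqref{law} below.
\end{proof}

\section{Further regularity}

\subsection{Stable Schauder estimates}
For fixed $\sigma>0$, equation \eqref{lingen} may be tested with functions that do not vanish on $\Sigma$. Indeed, $A\nabla w+F$ is bounded, so a cut-off at $y\sim\varrho$ produces errors of order $\varrho^\sigma$. We shall also use that, for a compactly supported Lipschitz function $\phi$,
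\begin{equation}\label{dirac}
\int_{y>0}\sigma y^{\sigma-1}\phi=-\int_{y>0}y^\sigma\partial_y\phi=\int_\Sigma\phi+O(\sigma)\|\nabla\phi\|_{L^\infty},
\end{equation}
where the implied constant depends on the support.

\begin{proof}[Proof of Theorem \ref{schauder}]
We abbreviate $Q_R^+$ to $R$ in the norms. First let $A=\mathbb I$ and $\mathbf b=0$. We claim that there are $\sigma_0$ and $C$ such that, for $\sigma\le\sigma_0$ and $\frac12\le r<R\le1$,
\begin{equation}\label{claim}
[\nabla w]_{\alpha,r}\le\frac12[\nabla w]_{\alpha,R}
+C\Big(\frac{\|\nabla w\|_{\infty,R}}{(R-r)^\alpha}+[F]_{\alpha,R}+\|f\|_{\infty,R}\Big).
\end{equation}

Suppose not. Then there are $\sigma_k\to0$, radii $r_k<R_k$, and solutions $w_k$ with $[\nabla w_k]_{\alpha,R_k}=1$, for which the expression in parentheses tends to $0$ and
\[
|\nabla w_k(z_k,t_k)-\nabla w_k(\bar z_k,t_k)|>\tfrac12d_k^\alpha,\qquad d_k=|z_k-\bar z_k|,
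\]
at some points of $Q_{r_k}^+$. It follows that $d_k/(R_k-r_k)\to0$. Write $z_k=(x_k',y_k)$. Along a subsequence, one of the following occurs.
\begin{itemize}
\item[]{\bf Case 1:} $y_k/d_k\to\infty$. We set $\hat z_k=z_k$ and $l_k=L_k=y_k/d_k$.
\item[]{\bf Case 2:} $y_k/d_k$ is bounded. We set $\hat z_k=(x_k',0)$, $l_k=0$ and $L_k=1$.
\end{itemize}
With $P_k=\nabla w_k(\hat z_k,t_k)$, define
\begin{multline*}
v_k(z,t)=d_k^{-1-\alpha}\Big(w_k(\hat z_k+d_kz,t_k+d_kt)-w_k(\hat z_k,t_k)-d_kP_k\cdot z\\
-\int_{t_k}^{t_k+d_kt}\big(P_k+F_k(\hat z_k,s)\big)\cdot e_n\,ds\Big).
\end{multline*}
The domains exhaust $\R^n\times(-\infty,0]$ in Case 1 and $\{y>0\}\times(-\infty,0]$ in Case 2. Both $v_k$ and $\nabla v_k$ vanish at $(0,0)$, and $[\nabla v_k(\cdot,t)]_{C^{0,\alpha}}\le1$. With $Y=l_k+y$,
\begin{equation}\label{blow}
\sigma_kY^{\sigma_k-1}\partial_tv_k=\dv\big(Y^{\sigma_k}(\nabla v_k+\tilde F_k)\big)+Y^{\sigma_k}\tilde f_k,
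\end{equation}
where $\tilde F_k$ and $\tilde f_k$ tend to $0$ in $L^\infty$ on bounded sets.

\smallskip
\noindent{\bf The fast limit.}
The functions $W_k(z,\tau)=v_k(z,\sigma_k\tau/L_k)$ solve
\[
\partial_\tau W_k=\frac Y{L_k}\big(\dv(\nabla W_k+\tilde F_k)+\tilde f_k\big)+\frac{\sigma_k}{L_k}(\nabla W_k+\tilde F_k)\cdot e_n .
\]
Here $Y/L_k\to1$ in Case 1 and $Y/L_k=y$ in Case 2. Let $\phi(z)$ be a test function supported in $\{Y>0\}$. Since $|\nabla W_k(z,\tau)-\nabla W_k(0,\tau)|\le|z|^\alpha$,
\[
\Big|\frac d{d\tau}\int W_k\phi\Big|\le C_\phi+|\nabla W_k(0,\tau)|\,\Big|\int\phi\Big| .
\]
Taking $\phi=\partial_i\psi$ with $\int\psi=1$ shows that $\nabla W_k$ is bounded on bounded sets. A general $\phi$ then shows that averages of $W_k$ are uniformly Lipschitz in $\tau$. In view of the $C^{1,\alpha}$ bound in space, $W_k$ and $\nabla W_k$ converge uniformly on bounded sets along a subsequence. The limit $W$ satisfies
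\[
W(0,0)=0,\qquad\nabla W(0,0)=0,\qquad[\nabla W(\cdot,\tau)]_{C^{0,\alpha}}\le1 .
\]
Moreover $\nabla W(\cdot,0)$ is not constant, because the images of $z_k$ and $\bar z_k$ stay bounded.

In Case 1, $W$ solves the heat equation. For each $\xi\in\R^n$, the function $\nabla W(z+\xi,\tau)-\nabla W(z,\tau)$ is a bounded ancient solution, hence constant. So $\nabla W(\cdot,0)$ is affine. Being globally $\alpha$-H\"older, it is constant, a contradiction.

In Case 2, $\partial_\tau W=y\Delta W$ for $y>0$. Test \eqref{blow} with $\phi\in C_c^\infty(\R^n)$. We get
\[
\frac d{d\tau}\int_{y>0}\sigma_ky^{\sigma_k-1}W_k\phi=O(\sigma_k).
\]
By \eqref{dirac}, the trace $W^0(x')$ of $W$ on $\Sigma$ does not depend on $\tau$. The fast equation does not determine it, and we turn to the other time scale.

\smallskip
\noindent{\bf The slow limit in Case 2.}
Fix $\xi\in\R^{n-1}$ and set
\[
u_k(z,t)=v_k(x'+\xi,y,t)+v_k(x'-\xi,y,t)-2v_k(z,t).
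\]
Then $|u_k|+|\nabla u_k|\le C_\xi$, and $u_k$ solves an equation of the form \eqref{blow}. For $\phi\in C_c^\infty(\R^n)$, the functions $t\mapsto\int\sigma_ky^{\sigma_k-1}u_k\phi$ are therefore uniformly Lipschitz. By \eqref{dirac} and the gradient bound, a subsequence of the traces of $u_k$ converges locally uniformly in $\R^{n-1}\times(-\infty,0]$ to a continuous function $u^0$.

We may also assume that $u_k\rightharpoonup u$ and $\nabla u_k\rightharpoonup\nabla u$ weakly-$*$. The trace of $u$ is $u^0$, and the equation becomes $\partial_t(u^0\delta_\Sigma)=\dv(\one_+\nabla u)$, which is \eqref{slow}. By Theorem \ref{liouville} i),
\[
u^0(x',0)=W^0(x'+\xi)+W^0(x'-\xi)-2W^0(x')
\]
does not depend on $x'$. As $\xi$ is arbitrary, $\nabla'W^0$ is affine, hence constant. The normalization at the origin gives $W^0=0$.

Thus $W$ solves \eqref{fast}. Let $\psi\in C_c^\infty(B_1^+)$ have integral one, and put $\psi_\varrho=\varrho^{-n}\psi(\cdot/\varrho)$. Testing \eqref{fast} with $\nabla\psi_\varrho$ gives $|\frac d{d\tau}\int\psi_\varrho\nabla W|\le C\varrho^{\alpha-1}$. Hence $|\nabla W|\le C\varrho^\alpha$ and $|W|\le C\varrho^{1+\alpha}$ in $Q_\varrho^+$. By Theorem \ref{liouville} ii), $\nabla W$ is constant. This contradiction proves \eqref{claim}.

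\smallskip
\noindent{\bf Variable coefficients.}
Apply \eqref{claim} with $F+(A-\mathbb I)\nabla w$ and $f+\mathbf b\cdot\nabla w$ as data. Use the interpolation inequality
\[
\|\nabla w\|_{\infty,R}\le\varrho^\alpha[\nabla w]_{\alpha,R}+C\varrho^{-1}\|w\|_{\infty,R},
\]
with $\varrho$ a small multiple of $R-r$. If $\eta_0$ is small, we obtain
\[
[\nabla w]_{\alpha,r}\le\frac34[\nabla w]_{\alpha,R}+\frac{C\|w\|_{\infty,1}}{(R-r)^{1+\alpha}}+C\big([F]_{\alpha,1}+\|f\|_{\infty,1}\big).
\]
The seminorms are finite by assumption. Iterating along radii with geometrically decreasing gaps removes the first term on the right, and interpolation completes the proof.
\end{proof}

\subsection{The equation for the level sets}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $v$ be defined by \eqref{hodo}. In its positivity set, $p$ is locally in $W^{2,1}_l$ for every $l<\infty$. Test \eqref{weak} with $\phi(x',p,t)$, where $\phi\in C_c^\infty(\{y>0\})$, and change variables, using
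\[
dx=(1+\partial_yv)\,dz,\qquad\nabla p=\frac{(-\nabla'v,1)}{1+\partial_yv},\qquad\partial_tp=\frac{1-\partial_tv}{1+\partial_yv}.
\]
We obtain, in $Q_{1/3}^+$,
\begin{equation}\label{veq}
\sigma y^{\sigma-1}\partial_tv=\dv\big(y^\sigma\Phi(\nabla v)\big)-y^\sigma g\,(1+\partial_yv),
\qquad\Phi(q)=\Big(q',\frac{q_n-|q'|^2}{1+q_n}\Big),
\end{equation}
where $g$ is evaluated at $(x',y-t+v,t)$. Note that $\Phi(0)=0$ and $D\Phi(0)=\mathbb I$.

As before, the test functions need not vanish on $\Sigma$. Use $\varrho^{-\sigma}\vartheta(y/\varrho)\phi(x',t)$, where $\vartheta\ge0$ is a cut-off function with $\vartheta(0)=1$, and let $\varrho\to0$ with $\sigma$ fixed. Since $\int_0^\infty\sigma y^{\sigma-1}\vartheta=-\int_0^\infty y^\sigma\vartheta'>0$, this gives
\begin{equation}\label{law}
\partial_th=\Phi\big(\nabla v(x',0,t)\big)\cdot e_n .
\end{equation}
With \eqref{vest}, part i) is complete.

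For ii), we have $g=G(x',y-t+v,t,y)$ in \eqref{veq}. Fix radii $\frac13=R_0>R_1>\dots>\frac14$. We show by induction that
\begin{equation}\label{induct}
\|\nabla D_{x'}^kv\|_{\alpha,Q_{R_k}^+}\le C_k\delta .
\end{equation}
The case $k=0$ is \eqref{vest}. Assume \eqref{induct} up to order $k-1$, and let $w$ be a tangential difference quotient of a component of $D_{x'}^{k-1}v$. Then $w$ is continuous, $|w|\le C\delta$, and $\|\nabla w\|_\alpha$ is finite.

By \eqref{veq}, $w$ solves \eqref{lingen} with $\mathbf b=-Ge_n$. The matrix $A$ is $D\Phi(\nabla v)$ if $k\ge2$, and the average of $D\Phi$ between two values of $\nabla v$ if $k=1$. In both cases $\|A-\mathbb I\|_\alpha\le C\delta_0\le\eta_0$, with $C$ independent of $k$. The terms $F$ and $f$ contain only derivatives of $\Phi$, derivatives $D_x^jG$ with $j\le k$, and derivatives $\nabla D_{x'}^jv$ with $j\le k-1$, or difference quotients controlled by them. Hence $[F]_\alpha+\|f\|_\infty\le C_k\delta$.

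Theorem \ref{schauder}, rescaled, bounds $\|\nabla w\|_{\alpha,Q_{R_k}^+}$ independently of the increment. Letting the increment tend to zero proves \eqref{induct}. The bounds for $D^k_{x'}h$ follow, and those for $\partial_tD^k_{x'}h$ follow by differentiating \eqref{law}.
\end{proof}

\section{The incompressible limit}

\begin{proof}[Proof of Theorem \ref{limit}]
i) Let $\delta_0$ be given by Theorem \ref{main} with $\alpha=\frac12$. Translate $(x_0,t_0)$ to the origin. Apply Lemma \ref{speed} with $c=|\nabla\varphi(0,0)|$, with $Oe_n=\nabla\varphi(0,0)/c$, and with $r$ small and fixed. In the new variables, for $|x|,|t|\le2$,
\[
|\varphi-(x_n+t)|\le\delta_0/4,
\]
and the source is bounded by $\delta_0$, with bounded derivatives in $x$.

For large $m$ we have $|p_m-\varphi_+|\le\delta_0/4$ in this region, and $p_m=0$ where $x_n+t\le-\delta_0/2$. Hence
\[
(x_n+t-\delta_0)_+\le p_m\le(x_n+t+\delta_0)_+ .
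\]
Apply Theorem \ref{main} in the cylinder with vertex $(-e_n/8,1/8)$. In a fixed neighbourhood of the origin, the free boundaries are graphs which are bounded in every $C^k$ in space and Lipschitz in time, uniformly in $m$. For large $m$, $p_m$ is positive on each compact subset of $\{\varphi>0\}$ and vanishes on each compact subset of $\{\varphi<0\}$. So the graphs converge uniformly to $\{\varphi=0\}$. Interpolation gives convergence in $C^k$.

ii) We use barriers, as is customary for this limit \cite{KP}. Choose $R$ with $\varphi\le-1$ for $|x|\ge R$. In $B_R\times[0,T]$ set
\[
\varphi^\pm=\varphi\pm\kappa(t)(1+R^2-|x|^2),\qquad\kappa(t)=K\sigma e^{Kt}.
\]
We first fix $K$ large and then take $\sigma$ small, so that $\varphi^\pm<0$ near $\partial B_R$ and $\nabla\varphi^\pm\ne0$ on $\{\varphi^\pm=0\}$. We extend $(\varphi^\pm)_+$ by zero outside $B_R$.

Since $\nabla\varphi\ne0$ on $\{\varphi=0\}$, the boundary condition in \eqref{hs} gives $|\partial_t\varphi-|\nabla\varphi|^2|\le C|\varphi|$. The smooth function $\Delta\varphi+G(\varphi)$ vanishes in $\{\varphi\ge0\}$, so it is $O(\kappa^2)$ in $\{\varphi^\pm>0\}$. In that set we also have $|\varphi|\le\varphi^\pm+C\kappa$. As $G$ is nonincreasing, we find there
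\[
\pm\big(\partial_t\varphi^\pm-|\nabla\varphi^\pm|^2\big)\ge(K-C)\kappa-C\varphi^\pm,\qquad
\pm\big(\Delta\varphi^\pm+G(\varphi^\pm)\big)\le-\kappa ,
\]
with $C$ independent of $K$ and $\sigma$. For $K\ge C$ it follows that
\[
\pm\big(\cP\varphi^\pm-G(\varphi^\pm)\varphi^\pm\big)\ge(\kappa-C\sigma)\varphi^\pm\ge0 .
\]
By \eqref{barweak}, $(\varphi^+)_+$ is a weak supersolution and $(\varphi^-)_+$ a weak subsolution. The reaction term is locally Lipschitz in $\rho$, so the comparison principle for bounded, compactly supported solutions of the Cauchy problem applies \cite{PQV,Vaz}. It gives
\[
(\varphi^-)_+\le p_m\le(\varphi^+)_+ .
\]
The assumptions of i) are therefore satisfied, and $|h_m-h_\infty|\le C/m$. Interpolating this bound with the uniform $C^N$ bounds gives $\|h_m(\cdot,t)-h_\infty(\cdot,t)\|_{C^k}\le C_Nm^{-1+k/N}$ for every $N>k$.
\end{proof}

\end{document}
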